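\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper, total={6.5in, 10in}]{geometry}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\aver}[1]{\langle #1 \rangle}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\Kc}{K_{\mathrm{c}}}
\newcommand{\Ks}{K_{\mathrm{s}}}
\newcommand{\bA}{\mathbf{A}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Asymmetric transport for interacting lattice fermions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

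\begin{abstract}
We study weakly interacting fermions on a two-dimensional lattice with an interface that carries one chiral branch of edge modes, possibly spin degenerate. Although the system is gapless, a quasi-local unitary conjugates its Hamiltonian to an operator lying between $1-C|\lambda|$ and $1+C|\lambda|$ times the free one. Here $\lambda$ is the coupling and $C$ does not depend on the size of the system. Below a fixed energy, the many-body spectrum is that of the chiral Luttinger liquid, with exact multiplicities, and signals travel along the interface in one direction only, for all times. The proofs use conservation of momentum in place of a spectral gap.
\end{abstract}

\section{Introduction}\label{sec:intro}

Two insulators in different topological phases, placed side by side, conduct along their common interface, and they favor one direction. This asymmetric transport underlies the quantum Hall effect \cite{Halperin}. For independent electrons it is well understood. Quinn and Bal \cite{QB} computed the interface conductivity of Dirac operators with domain walls in the mass and in the electric and magnetic fields: it counts, with signs, the branches of spectrum that cross the Fermi level. The bulk quantities in their formula have since been identified with Hall conductivities \cite{Bal}, and edges are known to carry absolutely continuous spectrum in great generality \cite{FGW,BW,BY}.

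Electrons interact, however, and then there are no branches to count. The accepted picture \cite{Halperin,Wen,Stone} is that a chiral branch becomes a \emph{chiral Luttinger liquid}. Its low-lying many-body levels should be those of a free chiral field, with multiplicities $1,1,2,3,5,\dots$, and every low-energy disturbance should move downstream. The interacting system is gapless and in general not solvable, so the stability theory of gapped phases gives neither statement. We prove both, for weak interactions and uniformly in the size of the system.

Let $h$ be a bounded self-adjoint operator of finite range on $\ell^2(\Z^2;\mathbb{C}^n)$ that commutes with translations in $y$. Its coefficients may depend on $x$ in any way, so domain walls, magnetic fields and half-plane edges are allowed. Let $\hat h(k)$ be its Fourier transform in $y$. We assume that one branch crosses the Fermi level, once.
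\begin{itemize}
\item[(H)] The operator $\hat h(k)$ is invertible for all $k\in\mathbb{R}/2\pi\Z$ except one, $k_F$. Zero is a simple isolated eigenvalue of $\hat h(k_F)$, and the branch $\eps(k)$ through it has nonzero slope.
\end{itemize}
After a gauge transformation, a reflection and a change of units, $k_F=0$ and $\eps'(0)=1$. Example 1 in Section \ref{sec:obs} verifies (H) for a lattice Dirac operator with a domain wall.

We give the fermions $N\ge1$ spin components, on which $h$ acts trivially, and place them on the cylinder $\Lambda=\Z\times(\Z/L\Z)$, with $L$ large compared to the ranges of $h$ and of the interaction. The boundary condition is antiperiodic, so $k\in\frac{2\pi}{L}(\Z+\frac12)$. Let $\Omega$ be the Fermi sea and $\mathcal{F}$ the Fock space of particles and holes built on it. On $\mathcal F$ we have the free Hamiltonian $H_0\ge0$, the charge $Q$, and the momentum $K$, defined modulo $2\pi$ by requiring $e^{-iK}$ to be the unit translation in $y$. All three annihilate $\Omega$. For an even operator $A$ we write $A_y$ for its translate by $y$ and $A_\bullet=\sum_{y=1}^LA_y$. The interacting Hamiltonian is
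\begin{equation}\label{eq:H}
H_\lambda=H_0+\lambda V,\qquad V=\sum_{|x|\le R}V^x_\bullet .
\end{equation}
Each $V^x$ is a self-adjoint polynomial in the fields within distance $r_0$ of $(x,0)$, has norm at most one, and is invariant under $U(N)$. For $N=1$ this only means that it conserves charge. The width $R<\infty$ is arbitrary. \emph{Constants below depend on $h$, $N$ and $r_0$, but never on $L$ or $R$}, unless indicated.

Our first result (Theorem \ref{thm:stab}) is that a quasi-local unitary $U_\lambda$ gives
\begin{equation}\label{eq:main}
(1-C|\lambda|)H_0\;\le\;U_\lambda^*(H_\lambda-E_\lambda-\mu_\lambda Q)U_\lambda\;\le\;(1+C|\lambda|)H_0
\end{equation}
on all of $\mathcal F$, for suitable numbers $E_\lambda,\mu_\lambda$. The chiral interface is thus a stable \emph{gapless} phase, in the same strong sense in which gapped phases are stable. The second (Theorem \ref{thm:spec}) identifies every many-body level below a fixed energy. The third (Theorem \ref{thm:oneway}) is a one-way Lieb--Robinson bound: at low energy, a perturbation at $y=0$ is felt at time $t$ only in a narrow cone around $y=t$.

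The mechanism is simple. A particle or hole near the Fermi level has positive momentum, comparable to its energy. An excited state of total momentum zero must therefore contain a bulk quasi-particle, or enough edge quasi-particles for their momenta to add up to $2\pi$. Either way its energy is bounded below. An interaction that conserves momentum sees this hidden gap. The difficulty is to show that the gap survives: $V$ has norm of order $LR$, and states of bounded energy can contain of order $\sqrt L$ quasi-particles.

For gapped systems, bounds of the form \eqref{eq:main} go back to Bravyi, Hastings and Michalakis \cite{BHM,BH}; the gap of free fermions is stable by \cite{Hastings,DS}. We borrow from \cite{BH} the strategy of combining the quasi-adiabatic flow \cite{HW,BMNS,BTW} with a relative form bound. What is new is a form bound with respect to a gapless $H_0$. The closest results on interacting edges are those of Antinucci, Mastropietro and Porta \cite{AMP}. Using the renormalization group, they constructed the imaginary-time correlations of single-mode edges, proved quantization of the edge conductance, and found spin-charge separation. Mastropietro and Porta \cite{MP} extended this to several channels, and real-time response of interacting chains in a slow-driving limit is treated in \cite{PSS}. Equilibrium edge currents at positive temperature are studied in \cite{LMTW}. To our knowledge, these methods give neither the many-body spectrum nor bounds on the dynamics valid for all times. Such information is available for the solvable Luttinger model \cite{ML,Haldane}.

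We do not treat strong coupling, disorder along the interface, or several branches with different Fermi momenta. Section \ref{sec:spec} contains the stability theorem and the spectrum. Section \ref{sec:obs} treats the dynamics and ends with three examples. Appendix \ref{sec:app} collects the Wick calculus and the locality estimates.

\section{Spectral analysis}\label{sec:spec}

By (H) there is $\Delta\in(0,1]$ such that $\eps$ is analytic with $\frac12\le\eps'\le2$ on $|k|\le2\Delta$, and all spectrum of the $\hat h(k)$ in $[-\Delta,\Delta]$ lies on this piece of the branch. The normalized eigenvector $u_k$ can be chosen smooth in $k$. By the Combes--Thomas estimate for the Riesz projection, it and its $k$-derivatives are $O(e^{-c|x|})$. Let $a_{k\alpha}$ annihilate the mode $L^{-1/2}e^{iky}u_k$ with spin $\alpha$. An \emph{edge quasi-particle} is a particle with $k>0$ or a hole with $k<0$. It has momentum $|k|>0$ and energy between $|k|/2$ and $2|k|$.

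Set $\eta=\Delta/32$. For $0<\rho\le\eta$, let $\cL_\rho$ be the span of the configurations of edge quasi-particles with $\sum|k|\le\rho$. On this space we take $K=\sum|k|$, so $K/2\le H_0\le2K$. A configuration of energy at most $\Delta$ has $\sum|k|\le2$, and hence
\begin{equation}\label{eq:gap}
\Ran1(H_0\le\rho/2)\;\subset\;\cL_\rho\;=\;\Ran\big(1(H_0\le\Delta)\,1(|K|\le\rho)\big).
\end{equation}
This is the hidden gap.

We may regard $\cL_\eta$ as the subspace $K\le\eta$ for ideal chiral fermions, with $k$ running over all of $\frac{2\pi}L(\Z+\frac12)$. There we define
\[
J_q=\sum_{k,\alpha}\wick{a_{k\alpha}^*a_{k+q,\alpha}},\qquad \Kc=\frac{\pi}{NL}\Big(Q^2+2\sum_{q>0}J_q^*J_q\Big),\qquad \Ks=K-\Kc .
\]
These are the usual charge and spin parts of the momentum. They commute and are nonnegative, and $\Ks=0$ when $N=1$ \cite{Haldane}. The norms $\norm{\cdot}_{m,p}$, which measure localization near $p\in\Lambda$, are defined in Appendix \ref{sec:app}. The main results of this section are the following.

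\begin{theorem}\label{thm:stab}
Assume (H). There are $\lambda_0,C>0$, with $C\lambda_0\le\frac18$, such that for $|\lambda|\le\lambda_0$ and all $L,R$ there exist real numbers $E_\lambda$ and $\mu_\lambda=O(\lambda)$, and a unitary $U_\lambda$ commuting with translations and with $U(N)$, for which
\[
G_\lambda:=U_\lambda^*(H_\lambda-E_\lambda-\mu_\lambda Q)U_\lambda\quad\text{satisfies}\quad(1-C|\lambda|)H_0\le G_\lambda\le(1+C|\lambda|)H_0 .
\]
Moreover $\norm{U_\lambda^*AU_\lambda}_{m,p}+\norm{U_\lambda AU_\lambda^*}_{m,p}\le C_m\norm A_{m,p}$ for all $m$, $p$ and $A$.
\end{theorem}

So $U_\lambda\Omega$ is the unique ground state at chemical potential $\mu_\lambda$. By the min-max principle, each excitation energy in each sector of charge and momentum is its free value up to a factor $1+O(\lambda)$.

\begin{theorem}\label{thm:spec}
For $|\lambda|\le\lambda_0$, the operator $G_\lambda$ leaves $\cL_\eta$ invariant. On the orthogonal complement it exceeds $\eta/4$, and it exceeds $\Delta/2$ there if $|K|\le\eta$. There are velocities $v_{\rm c},v_{\rm s}=1+O(\lambda)$ such that, on the part of $\cL_\eta$ with momentum $K$,
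\[
\norm{G_\lambda-v_{\rm c}\Kc-v_{\rm s}\Ks}\le CK^2 .
\]
\end{theorem}

The numbers $E_\lambda,\mu_\lambda,v_{\rm c},v_{\rm s}$ may depend on $L$ and $R$. For $N=1$, consider the sector with charge $Q$ and momentum $K=\frac{2\pi}L(\frac12Q^2+j)\le\eta$. The theorem says that its number of levels below $\Delta/2$ is exactly the number of partitions of $j$, and that all of them equal $v_{\rm c}K+O(K^2)$.

The proofs occupy the remainder of the section. We write $X\preceq Y$ if $|\aver{\Psi,X\Psi}|\le\aver{\Psi,Y\Psi}$ for all $\Psi$, and put $\omega(A)=\aver{\Omega,A\Omega}$. A quantity is $O(s^\infty)$ if it is $O(s^m)$ for every $m$. We begin with operators that vanish at low energy.

\begin{lemma}\label{lem:null}
Let $0<\kappa\le1$. For $p$ in a finite subset of $\Lambda$, let $X_p$ be even and self-adjoint, with $\norm{X_p}_{48,p}\le1$ and $X_p\,1(H_0\le\kappa)=0$. Then $\sum_pX_p\preceq C\kappa^{-12}H_0$.
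\end{lemma}

\begin{proof}
We test for quasi-particles in larger and larger balls, at lower and lower energies, and show that $X_p$ is very small when none is found.

Fix $p$ and write $X=X_p$. Let $\zeta$ be a smooth function with $0\le\zeta\le1$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $j\ge0$, let $1_j$ be the indicator of the ball of radius $4^j$ around $p$, and set
\[
\zeta_j^\pm=\zeta(\pm2^jh),\qquad\xi_j=\sum_\pm\zeta_j^\pm1_j\zeta_j^\pm,\qquad\phi_j=\Gamma(1-\xi_j),\qquad\Phi_j=\phi_0\phi_1\cdots\phi_j,
\]
with $\Phi_{-1}=1$. The operator $\xi_j$ commutes with $\sgn h$ and satisfies $0\le\xi_j\le1$. Its sum over the centers $p$ is at most $C2^{5j}|h|$. Hence \eqref{eq:Gamma} gives
\begin{equation}\label{eq:detect}
\sum_p\norm{(1-\phi_j)\Psi}^2\le C2^{5j}\aver{\Psi,H_0\Psi}.
\end{equation}

For $l<j$ we have $\zeta_j^\pm\zeta_l^\pm=\zeta_l^\pm$, so by \eqref{eq:kernel},
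\[
\norm{(1-\xi_j)\zeta_l^\pm1_l}=\norm{\zeta_j^\pm(1-1_j)\zeta_l^\pm1_l}=O((2^{-j})^\infty).
\]
Let $f=\zeta_{j-1}^\pm1_{j-1}e_i$. The vector $(1-\xi_{j-1})\cdots(1-\xi_0)f$ differs from $f$ by a sum of $2j$ vectors of the form $\zeta_l^\pm1_lf'$, with $l<j$ and $\norm{f'}\le1$. Applying $1-\xi_j$ and using \eqref{eq:Gamma}, we get
\begin{equation}\label{eq:empty}
\norm{b(f)\Phi_j}=O((2^{-j})^\infty).
\end{equation}

We claim that
\begin{equation}\label{eq:XPhi}
\norm{X\Phi_j}\le C\kappa^{-12}2^{-6j}.
\end{equation}
Since $\norm X\le1$, we may assume $2^{-j/2}\le c\kappa$ with $c$ small. Let $Z$ be the conditional expectation of $X^2$ onto the ball of radius $2^{j/4}$ around $p$. Then $\norm{Z-X^2}\le C2^{-12j}$, and $Z$ involves $d\le C2^{j/2}$ Majorana operators. Put $\theta=1-\zeta_{j-1}^+-\zeta_{j-1}^-$. By \eqref{eq:interp} and \eqref{eq:empty},
\[
\norm{\Phi_j^*(Z-\Pi_\theta Z)\Phi_j}=O((2^{-j})^\infty).
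\]
The operator $\Pi_\theta Z$ is a polynomial in the fields of a subspace of $\mathfrak h$ of complex dimension at most $d$, contained in $\Ran1(|h|\le2^{2-j})$. Its norm can be computed on the Fock space over that subspace. Every vector $\Psi$ in that Fock space has energy at most $d\,2^{2-j}\le\kappa$, and the same holds for the first tensor factor of $\mathcal V_\theta\Psi$. So $\Pi_\theta(X^2)\Psi=0$, and therefore $\norm{\Pi_\theta Z}\le\norm{Z-X^2}$. Altogether $\norm{\Phi_j^*X^2\Phi_j}\le C2^{-12j}$, which proves \eqref{eq:XPhi}.

Now insert $1-\Phi_J=\sum_{j=0}^J\Phi_{j-1}(1-\phi_j)$ on both sides of $X$ and let $J\to\infty$. By \eqref{eq:XPhi}, $X\Phi_J\to0$ and $\norm{\Phi_{l-1}^*X\Phi_{j-1}}\le C\kappa^{-12}2^{-3j-3l}$. Thus
\[
|\aver{\Psi,X\Psi}|\le C\kappa^{-12}\Big(\sum_{j\ge0}2^{-3j}\norm{(1-\phi_j)\Psi}\Big)^2 .
\]
We sum over $p$ and use Minkowski's inequality and \eqref{eq:detect}. The series $\sum_j2^{-3j+5j/2}$ converges, and the lemma follows.
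\end{proof}

Next we estimate products of low-energy fields. For $2\kappa\le\Delta$, call a vector \emph{$\kappa$-soft} if it is a combination of the edge modes with $|\eps(k)|\le2\kappa$, with coefficients bounded by $L^{-1/2}$.

\begin{lemma}\label{lem:mono}
Let $m\ge4$ be even, let $2m\kappa<\pi$, and let $f_1,\dots,f_m$ be $\kappa$-soft. Then
\[
\big(\wick{\gamma(f_1)\cdots\gamma(f_m)}\big)_\bullet\preceq C^m\kappa^{m/2-2}H_0 .
\]
\end{lemma}

\begin{proof}
For dyadic $\rho$, let $f^\rho$ and $f^{\le\rho}$ be the parts of a soft vector $f$ with $\rho/2<|k|\le\rho$ and with $|k|\le\rho$. Let $\mathcal N_\rho$ count the edge quasi-particles with $\rho/2<|k|\le\rho$. Counting momenta and using Parseval's identity, we have
\[
\norm{f^{\le\rho}}^2\le C\rho,\qquad\sum_y\norm{b(f^\rho)_y\Psi}^2\le C\aver{\Psi,\mathcal N_\rho\Psi},\qquad\sum_\rho\rho\,\mathcal N_\rho\le CH_0 .
\]

Expand the Wick product into $2^m$ terms $b^*\cdots b^*b\cdots b$. The sum over translations forces the created and annihilated momenta to agree modulo $2\pi$. Both totals are below $4m\kappa<2\pi$, so they are equal. All momenta are positive, so terms with only creators or only annihilators vanish.

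Split each remaining term according to the dyadic classes $\rho$ and $\rho'$ of the largest created and the largest annihilated momentum, and according to the first creator and first annihilator that lie in these classes. A piece vanishes unless $1/(2m)\le\rho'/\rho\le2m$. Anticommute the distinguished creator to the far left and the distinguished annihilator to the far right. The other $m-2$ factors involve only momenta up to $\max(\rho,\rho')\le8\kappa$, so their product has norm at most $C^m\kappa^{m/2-2}(\rho\rho')^{1/2}$. By the Cauchy--Schwarz inequality in $y$, the expectation of the piece is at most
\[
C^m\kappa^{m/2-2}\aver{\Psi,\rho\,\mathcal N_\rho\Psi}^{1/2}\aver{\Psi,\rho'\mathcal N_{\rho'}\Psi}^{1/2}.
\]
Each $\rho$ is paired with $O(\log m)$ values of $\rho'$, so summing gives the result.
\end{proof}

To combine the two lemmas we need some filters. Fix an even $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Let $\varphi_E$ be the Schwartz function with $\int\varphi_E(t)e^{i\nu t}dt=\chi(\nu/E)$. Let $s_\rho$ be the sequence with Fourier series $\chi(4k/\rho)$ on $[-\pi,\pi]$. Set
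\[
\cT A=\int\varphi_{2\eta}(t)\,e^{itH_0}Ae^{-itH_0}dt,\qquad\cS_\rho A=\sum_{y\in\Z}s_\rho(y)A_y,\qquad\Pi^\kappa=\Pi_{\chi(h/\kappa)} .
\]
These maps commute with each other, with translations and with $U(N)$. The operator $\cT A$ changes $H_0$ by at most $4\eta$, and it has the same matrix elements as $A$ between vectors of $\cL_\eta$. The operator $\cS_\rho A$ changes $K$ by at most $\rho/2$, and $(\cS_\rho A)_\bullet=A_\bullet$. By \eqref{eq:cov} and \eqref{eq:kernel}, $\cT$ is bounded for each norm $\norm\cdot_{m,p}$, while $\cS_\rho$ and $\Pi^\kappa$ are bounded by powers of $1/\rho$ and $1/\kappa$.

\begin{lemma}\label{lem:local}
For $|x|\le R$, let $A^x$ be self-adjoint, $U(N)$-invariant and supported within distance $r$ of $(x,0)$, with $\norm{A^x}\le1$. Put $\bA=\sum_xA^x_\bullet$. There are real numbers $\mathsf m,\mathsf v,\mathsf g=O(\aver r^C)$, depending linearly on the $A^x$, such that:
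\begin{enumerate}
\item[(i)] $\cT\bA-\omega(\bA)-\mathsf mQ\preceq C\aver r^CH_0$;
\item[(ii)] the compression of $\bA$ to the part of $\cL_\eta$ with momentum $K$ equals
\[
\omega(\bA)+\mathsf mQ+\mathsf vK+\mathsf g(N\Kc-K)+O(\aver r^CK^2).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Each $A^x$ involves $d\le C\aver r^2$ Majorana operators. Let $\kappa_r=c\aver r^{-4}\le\eta$ with $c$ small, and let $\kappa\le\kappa_r$. By \eqref{eq:wick} and \eqref{eq:Pi},
\[
\Pi^\kappa\bA=\omega(\bA)+\bA^{(2)}+\bA^{(4)}+\cdots,
\]
where $\bA^{(m)}$ has Wick degree $m\le d$. Each vector $\chi(h/\kappa)e_i$ is a $\kappa$-soft vector times $Ce^{-c|x_i|}$, and this factor makes the sum over $x$ of order $\aver r$. There are at most $d^m$ monomials of degree $m$, so Lemma \ref{lem:mono} gives $\bA^{(m)}\preceq\aver r(Cd)^m\kappa^{m/2-2}H_0$ for $m\ge4$. We choose $c$ so that $Cd\sqrt{\kappa_r}\le\frac12$ and $2d\kappa_r<\pi$. Then
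\begin{equation}\label{eq:high}
\bA^{(4)}\preceq C\aver r^CH_0,\qquad\sum_{m\ge6}\bA^{(m)}\preceq C\aver r^C\kappa\,H_0 .
\end{equation}
By symmetry, the quadratic term has the form
\begin{equation}\label{eq:quad}
\bA^{(2)}=\sum_{k,\alpha}\chi(\eps(k)/\kappa)^2\,\sigma(k)\,\wick{a_{k\alpha}^*a_{k\alpha}} .
\end{equation}
Here $\sigma$ is real and independent of $\kappa$. It is a sum of Wick coefficients times entries of $\bar u_k$ and $u_k$ times phases $e^{iky}$ with $|y|\le2r$. So $\sigma$, $\sigma'$ and $\sigma''$ are $O(\aver r^C)$. We set $\mathsf m=\sigma(0)$ and $\mathsf v=\sigma'(0)$.

(i) Take $\kappa=\kappa_r$. We have $Q=\dG(\sgn h)$, and $\chi^2\sigma-\sigma(0)$, extended by $-\sigma(0)$ off the branch, is bounded by $C\aver r^C|h|$. With \eqref{eq:high} this gives
\[
\Pi^\kappa\bA-\omega(\bA)-\mathsf mQ\preceq C\aver r^CH_0 .
\]
The map $\cT$ fixes $1$ and $Q$, and preserves such bounds up to a constant. It remains to estimate
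\[
\cT\bA-\cT\Pi^\kappa\bA=\sum_x(Y^x-\Pi^\kappa Y^x)_\bullet,\qquad Y^x=\cS_{\kappa/2}\cT A^x .
\]
The operator $Y^x$ maps $\cL_{\kappa/4}$ to vectors with $|K|\le\kappa/2$ and $H_0\le\kappa/2+4\eta\le\Delta$. By \eqref{eq:gap} these lie in $\cL_{\kappa/2}$, where all quasi-particles have energy at most $\kappa$. So by \eqref{eq:Pi}, $Y^x-\Pi^\kappa Y^x$ vanishes on $\cL_{\kappa/4}$, which contains $\Ran1(H_0\le\kappa/8)$. Its $\norm\cdot_{48,(x,0)}$ norm is $O(\aver r^C)$, and Lemma \ref{lem:null} completes the proof of (i).

(ii) Suppose first that $0<2K\le\kappa_r$, and take $\kappa=2K$. Then $\bA$ and $\Pi^\kappa\bA$ have the same compression to the sector, by \eqref{eq:Pi}. The terms of degree at least six are $O(\aver r^CK^2)$ there, by \eqref{eq:high}. Taylor expansion of $\sigma$, with $\sum k^2\le K^2$, shows that \eqref{eq:quad} equals $\mathsf mQ+\mathsf vK+O(\aver r^CK^2)$.

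In $\bA^{(4)}$, each field $a_i$ has become $L^{-1/2}\sum_k\chi(\eps(k)/\kappa)e^{iky_i}u_k(x_i)a_{k\alpha}$. Replace $e^{iky_i}u_k(x_i)$ by $u_0(x_i)$. The change is $O(\aver r\kappa e^{-c|x_i|})$, so by Lemma \ref{lem:mono} this costs $O(\aver r^CK^2)$ on the sector. What remains is the sum over translates of a $U(N)$-invariant quartic Wick polynomial in the $N$ fields $\psi_\alpha=L^{-1/2}\sum_k\chi(\eps(k)/\kappa)a_{k\alpha}$ and their adjoints. Such a polynomial is a multiple of $\wick{(\sum_\alpha\psi_\alpha^*\psi_\alpha)^2}$, which is zero if $N=1$. We call the coefficient $\pi\mathsf g$; it does not depend on $\kappa$. On the sector the cutoffs equal one, and the term is
\[
\frac{\pi\mathsf g}{L}\sum_q\wick{J_qJ_{-q}}=\mathsf g(N\Kc-K).
\]
To check the last identity, note that $Q^2+2\sum_{q>0}J_q^*J_q$ differs from its Wick ordered form by a diagonal one-body operator. On a single quasi-particle with $|k|=\frac{2\pi}L(l+\frac12)$, that operator takes the value $1+2l=L|k|/\pi$.

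If $2K>\kappa_r$, then $K\le C\aver r^4K^2$, and (ii) follows from (i), because $\bA$ and $\cT\bA$ have the same compression to $\cL_\eta$. The case $K=0$ is trivial.
\end{proof}

We can now construct $U_\lambda$.

\begin{proof}[Proof of Theorem \ref{thm:stab}]
We take $\lambda>0$; the other sign is the same. For $0\le s\le1$ let $\tau^s_t(A)=e^{itH_s}Ae^{-itH_s}$, and define
\[
\cT_sA=\int\varphi_{4\eta}(t)\tau_t^s(A)\,dt,\qquad D_s=\int\Big(\int_{-\infty}^t\varphi_{4\eta}-1_{t>0}\Big)\tau_t^s(V)\,dt .
\]
Integration by parts gives $i[H_s,D_s]=V-\cT_sV$. Let $\partial_sU_s=-iD_sU_s$ with $U_0=1$. Then $U_s$ commutes with translations and with $U(N)$, and
\begin{equation}\label{eq:flow}
U_\lambda^*H_\lambda U_\lambda=H_0+\int_0^\lambda W_s\,ds,\qquad W_s=\sum_{|x|\le R}(w_s^x)_\bullet,\qquad w_s^x=\cS_\eta\big(U_s^*(\cT_sV^x)U_s\big).
\end{equation}
By \eqref{eq:LRfinite}, $D_s$ is a sum of terms localized at the sites of $\Lambda$, uniformly in every norm. So \eqref{eq:LR} gives the stated quasi-locality of $U_s$, and also
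\begin{equation}\label{eq:wloc}
\norm{w_s^x}_{m,(x,0)}\le C_m .
\end{equation}

Decompose each $w_s^x$ into shells as in \eqref{eq:shell}. The shell of radius $r$ has norm $O(\aver r^{-\infty})$, so Lemma \ref{lem:local} can be summed over $r$. This yields bounded continuous functions $\mathsf m(s),\mathsf v(s),\mathsf g(s)$ with
\begin{equation}\label{eq:TW}
\cT W_s-\omega(W_s)-\mathsf m(s)Q\preceq CH_0 .
\end{equation}
We define $E_\lambda=\int_0^\lambda\omega(W_s)ds$ and $\mu_\lambda=\int_0^\lambda\mathsf m(s)ds$.

The rest is a continuity argument. Suppose that
\begin{equation}\label{eq:boot}
G_s-H_0\preceq\tfrac14H_0+\eta\qquad\text{for }0\le s\le\lambda .
\end{equation}
Restrict $G_s$ to $\Ran1(|K|\le\eta)$. There $H_0\le2\eta$ on $\cL_\eta$ and $H_0\ge32\eta$ on the complement, by \eqref{eq:gap}. By min-max, $G_s$ has $\dim\cL_\eta$ eigenvalues in $[-\eta,4\eta]$, and the rest of its spectrum lies in $[23\eta,\infty)$. Let $P_s$ project onto the lower part.

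The operators $w_s^x$ and $W_s$ conserve $Q$ and change the value of $G_s$ by at most $8\eta$. Hence $W_s$ does not connect the two parts of the spectrum. In each charge sector $\partial_sG_s$ equals $W_s$ up to a scalar, so differentiating the Riesz formula gives $\partial_sP_s=0$. Thus
\begin{equation}\label{eq:inv}
\Ran P_s=\cL_\eta\qquad\text{and}\qquad W_s\cL_\eta\subset\cL_\eta .
\end{equation}
Also, $w_s^x$ maps $\cL_{\eta/2}$ to vectors with $|K|\le\eta$ and $G_s\le12\eta$, that is, into $\cL_\eta$. Since $\cL_\eta$ is invariant under $H_0$ and $0\le H_0\le2\eta$ on it, $w_s^x-\cT w_s^x$ vanishes on $\cL_{\eta/2}$. Lemma \ref{lem:null} with $\kappa=\eta/4$, together with \eqref{eq:wloc}, gives $W_s-\cT W_s\preceq CH_0$. Adding \eqref{eq:TW} and integrating, we obtain
\begin{equation}\label{eq:concl}
G_s-H_0\preceq Cs\,H_0\qquad\text{for }0\le s\le\lambda .
\end{equation}

Let $\lambda_0=\min(1,1/(8C))$. For fixed $L$ and $R$, we have $G_s-G_{s'}\preceq C_{L,R}|s-s'|(H_0+1)$, because $W_s$ is bounded and $Q\preceq CLH_0$. So the set of $\lambda\in[0,\lambda_0]$ for which \eqref{eq:boot} holds is closed, and by \eqref{eq:concl} it is open. It contains $0$, so it is all of $[0,\lambda_0]$.
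\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spec}]
Invariance is \eqref{eq:inv}. The bounds on the complement follow from $G_\lambda\ge\frac78H_0$ and \eqref{eq:gap}. On the sector, $H_0=K+O(K^2)$. Summing Lemma \ref{lem:local}(ii) over the shells of $w_s^x$ and inserting the result in \eqref{eq:flow}, we find
\[
G_\lambda=K+\int_0^\lambda\big(\mathsf v(s)K+\mathsf g(s)(N\Kc-K)\big)ds+O(K^2).
\]
This is the claim, with $v_{\rm s}=1+\int_0^\lambda(\mathsf v-\mathsf g)$ and $v_{\rm c}=v_{\rm s}+N\int_0^\lambda\mathsf g$.
\end{proof}

\section{Physical observable}\label{sec:obs}

We now turn to transport. The response of an observable $A$ at time $t$ to a kick $B$ at time zero is the commutator $[A(t),B]$, where $A(t)=e^{itH_\lambda}Ae^{-itH_\lambda}$. Write $\mathsf P_E=1(H_\lambda-E_\lambda-\mu_\lambda Q\le E)$. We say that $B$ is an \emph{$E$-probe} if $B$ and $B^*$ map $\Ran\mathsf P_E$ into $\Ran\mathsf P_{2E}$. For example, $\int\varphi_{E/2}(t)B_0(t)dt$ is an $E$-probe for every local charge-conserving $B_0$, and it is localized by \eqref{eq:LRfinite}. Some such restriction is needed, because a fast probe excites the bulk.

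\begin{theorem}\label{thm:oneway}
Assume (H). For each $\delta\in(0,1)$ there are $\lambda_\delta,E>0$ such that the following holds for $|\lambda|\le\lambda_\delta$ and all $L,R$. Let $A$ and $B$ be even, and let $B$ be an $E$-probe. If $t\ge0$ and $\ell:=\dist(y-t,L\Z)\ge\delta t$, then for all $m$, $x$ and $x'$,
\[
\norm{\mathsf P_E\,[A(t),B]\,\mathsf P_E}\le C_{m,\delta}\,\aver\ell^{-m}\norm A_{m,(x,y)}\norm B_{m,(x',0)} .
\]
\end{theorem}

In particular, the response upstream ($y\le0$) is $O((|y|+t)^{-\infty})$ until the signal has gone around the cylinder, however large $L$ is. This holds in every many-body state of energy at most $E$.

The idea is to write the low-energy dynamics as a translation followed by a slow one-dimensional evolution. For the latter we need a \emph{linear} light cone. Multiscale proofs of linear light cones for interactions with tails are due to Chen and Lucas \cite{CL} and to Kuwahara and Saito \cite{KS}. We give a short argument in that spirit, which keeps track of the speed.

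Let $z$ be even and self-adjoint, with $\norm z_{m,0}\le M_m$ for all $m$, and let $\sigma_t$ be the dynamics generated by $z_\bullet$. For an arc $I\subset\Z/L\Z$, let $I^r$ be its $r$-neighborhood, and let $\E_I$ be the conditional expectation onto $\Z\times I$. Define
\[
F(t,r)=\sup\big\{\norm{(1-\E_{I^r})\sigma_{t'}(A)}\;:\;|t'|\le t,\ I\text{ an arc},\ A=\E_IA\text{ even},\ \norm A\le1\big\}.
\]

\begin{lemma}\label{lem:cone}
There is $t_*$, depending only on $\delta$ and the $M_m$, such that the following holds. If $F(t_0,\delta t_0/4)\le t_0^{-4}$ for some $t_0\ge t_*$, then $F(t,3\delta t/4)=O(t^{-\infty})$ as $t\to\infty$. The constants depend only on $t_0$, $\delta$ and the $M_m$.
\end{lemma}

\begin{proof}
Write $z_\bullet$ as the sum of the translates of the shells of $z$. For an arc $J$, let $Z_J$ be the sum of the terms that meet both $J$ and its complement. Their total norm is at most $C\norm z_{3,0}$. Without them the dynamics preserves the algebra over $J$. So for $A=\E_JA$ and $t\ge0$, Duhamel's formula gives
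\begin{equation}\label{eq:leak}
\norm{(1-\E_J)\sigma_t(A)}\le2\int_0^t\norm{[Z_J,\sigma_s(A)]}\,ds ,
\end{equation}
and similarly for $t\le0$.

We first prove the crude bound
\begin{equation}\label{eq:crude}
F(t,r)=O(r^{-\infty})\qquad\text{for }r\ge t^{5/4}\ge1 .
\end{equation}
Delete the terms of radius greater than $r^{1/10}$, except those supported over $I$ or over the complement of $I^r$. This changes $\sigma_t(A)$ by $O(r^{-\infty})$. For the remaining dynamics and $r'\le r$, \eqref{eq:leak} bounds the leak beyond $I^{r'}$ by $C$ times the time integral of the leak beyond $I^{r'-3r^{1/10}}$. Iterating $l=\lfloor r^{9/10}/3\rfloor$ times gives $2(Ct)^l/l!=O(r^{-\infty})$.

Next, for integers $l\ge1$ and for $s\ge0$,
\begin{equation}\label{eq:rec}
F(lt,lr)\le2l\,F(t,r),\qquad F(lt,lr+s)\le2l\,F(t,r+s)+2l^2F(t,r)^2 .
\end{equation}
Indeed, cut the evolution into $l$ equal steps $\sigma$, and put $A_0=A$ and $A_j=\E_{I^{jr}}\sigma(A_{j-1})$. Then $\norm{\sigma^l(A)-A_l}\le lF(t,r)$, which gives the first bound. For the second, split $\sigma(A_{j-1})-A_j$ into its image under $\E_{I^{jr+s}}$ and a remainder. The remainder has norm at most $F(t,r+s)$. The image has norm at most $F(t,r)$, and after the remaining steps it lies within $lF(t,r)^2$ of the algebra over $I^{lr+s}$.

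Now define scales by
\[
l_j=\lceil t_j^{1/2}\rceil,\qquad t_{j+1}=l_jt_j,\qquad r_{j+1}=l_jr_j+t_j^{5/4},
\]
starting from $t_0$ and the radius $\delta t_0/4$. Since $r_{j+1}/t_{j+1}\le r_j/t_j+t_j^{-1/4}$, we have $r_j\le\delta t_j/2$ for all $j$ if $t_*$ is large. By \eqref{eq:crude} and \eqref{eq:rec}, the numbers $f_j=F(t_j,r_j)$ satisfy
\[
f_{j+1}\le O(t_j^{-\infty})+8t_jf_j^2 .
\]
For large $t_*$ this propagates the bound $f_j\le t_j^{-4}$. It also improves any bound $O(t_j^{-a})$ to $O(t_j^{-(4a-2)/3})$, so $f_j=O(t_j^{-\infty})$. Finally, if $t_{j+1}\le t<t_{j+2}$, the first bound in \eqref{eq:rec} with $l=\lceil t/t_j\rceil$ gives $F(t,3\delta t/4)\le2lf_j=O(t^{-\infty})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:oneway}]
Choose $\rho\le\eta$ so small that $\beta(k)=(\eps(k)-k)\chi(k/\rho)$ satisfies $|\beta'|\le\delta/8$, and put $E=\rho/8$. Theorem \ref{thm:spec} and the bound $G_\lambda\ge\frac78H_0$ give $\Ran\mathsf P_{2E}\subset U_\lambda\cL_\rho$. On $\cL_\rho$ we have
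\[
H_0=K+\sum_{k,\alpha}\beta(k)\wick{a_{k\alpha}^*a_{k\alpha}} .
\]
The last sum equals $z^0_\bullet$ plus a constant, where $z^0$ is quadratic and $\norm{z^0}_{m,0}\le C_{m,\delta}$. Also, $W_s$ preserves $\cL_\rho$ by \eqref{eq:inv}, so $W_s=\Pi^{2\eta}W_s$ there by \eqref{eq:Pi}. Let $z'$ be $\int_0^\lambda\sum_x\Pi^{2\eta}w_s^x\,ds$ minus its value in the tracial state, and let $z=z^0+z'$. Then by \eqref{eq:flow},
\begin{equation}\label{eq:eff}
U_\lambda^*H_\lambda U_\lambda=K+z_\bullet+\text{const}\qquad\text{on }\cL_\rho ,
\end{equation}
and $z_\bullet$ preserves $\cL_\rho$ and commutes with translations.

The kernel of $\chi(h/2\eta)$ decays rapidly in $|x_i|$, $|x_j|$ and $|y_i-y_j|$. So \eqref{eq:cov} and \eqref{eq:wloc} give $\sum_i\aver{p_i}^m\norm{\partial_i\Pi^{2\eta}w_s^x}\le C_m\aver x^{-2}$. Summing over $x$ and using \eqref{eq:shell}, we get $\norm{z'}_{m,0}\le C_m|\lambda|$, uniformly in $R$.

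We verify the hypothesis of Lemma \ref{lem:cone}. Let $\sigma^0_t$ and $F^0$ belong to $z^0$. This dynamics is quasi-free. Its one-particle propagator differs from the identity by the operator with fibers $(e^{it\beta(k)}-1)u_ku_k^*$. By non-stationary phase, the kernel of that operator is $O((\aver{x_i}\aver{x_j}|y_i-y_j|)^{-\infty})$ when $|y_i-y_j|\ge\delta|t|/4$. Hence \eqref{eq:shell} and \eqref{eq:cov} give $F^0(t,\delta t/4)=O(t^{-\infty})$. Fix $t_0\ge t_*$ with $F^0(t_0,\delta t_0/4)\le t_0^{-4}/2$.

Now write $\sigma_t=\sigma_t^0\circ\sigma'_t$, where $\sigma_t'$ has the time-dependent generator $\sigma^0_{-t}(z')_\bullet$. The argument for \eqref{eq:leak}, with $J=I$, shows that the leak of $\sigma'_t$ out of $I$ is at most $C(t_0,\delta)|\lambda|$ for $|t|\le t_0$. So $F(t_0,\delta t_0/4)\le t_0^{-4}$ if $\lambda_\delta$ is small, and Lemma \ref{lem:cone} applies. Since $F$ is increasing in $t$, we conclude that
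\begin{equation}\label{eq:F}
F(t,3\ell/4)\le F(\ell/\delta,3\ell/4)=O(\ell^{-\infty})\qquad\text{for }\ell\ge\delta t .
\end{equation}

Let $j=\lfloor t\rfloor$, $\tilde A=U_\lambda^*A(t-j)U_\lambda$ and $\tilde B=U_\lambda^*BU_\lambda$. By Theorem \ref{thm:stab} and \eqref{eq:LR}, these obey the same locality bounds as $A$ and $B$, up to constants. Because $B$ is an $E$-probe, the evolution in $\mathsf P_E[A(t),B]\mathsf P_E$ acts only on vectors of $U_\lambda\cL_\rho$. There \eqref{eq:eff} holds, and $e^{ijK}$ is the translation by $-j$. Therefore
\[
\norm{\mathsf P_E[A(t),B]\mathsf P_E}\le\norm{[\sigma_j(\tilde A_{-j}),\tilde B]} .
\]
The $y$-coordinates of the centers of $\tilde A_{-j}$ and $\tilde B$ are at least $\ell-1$ apart. Truncate both operators at radius $\ell/10$ by \eqref{eq:shell}. By \eqref{eq:F}, the evolution enlarges the first support by at most $3\ell/4$, up to an error $O(\ell^{-\infty})$. For large $\ell$ the supports remain disjoint, and the result follows.
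\end{proof}

We close with two examples to which the theorems apply, and one that shows the role of chirality.

\textbf{Example 1.} The lattice version of the Dirac operator with a mass domain wall is
\[
\hat h(k)=\sin k\;\sigma_2+S_k,\qquad S_k=\sin D_x\;\sigma_1+\big(m(x)+2-\cos k-\cos D_x\big)\sigma_3 ,
\]
where the $\sigma_i$ are the Pauli matrices and $e^{iD_x}$ is the shift. Suppose that $m(x)>-1$, that $m(x)=m_\pm$ for large $\pm x$, and that $m_+m_-<0$. Since $S_k$ anticommutes with $\sigma_2$, we have $\hat h(k)^2=\sin^2k+S_k^2$. In the eigenbasis of $\sigma_2$, the off-diagonal entries of $S_k$ are, up to phases, $m(x)+2-\cos k-e^{\pm iD_x}$. They are invertible for $k=\pi$. For $k$ near $0$ they are Fredholm of index $\pm1$, with kernels of dimension at most one. So (H) holds, with $\eps(k)=\pm\sin k$. It persists under small perturbations commuting with translations in $y$, such as a weak electric domain wall. The theorems apply with $N=1$ and any finite-range density-density interaction that is invariant under translations in $y$.

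\textbf{Example 2.} Take the same $h$ with $N=2$, and the Hubbard interaction, which is $U(2)$-invariant. The spectral flow, counted with spin, is now two. Theorem \ref{thm:spec} shows that, to leading order, every low-lying level is the sum of a charge energy and a spin energy, each with its own velocity. This is spin-charge separation for the spectrum itself.

\textbf{Example 3.} The operator $h\oplus(-h)$ has two branches moving in opposite directions. Couple the two copies by $\lambda\sigma_1$ on $|x|\le R$, with $R$ large. This opens a one-particle gap of order $|\lambda|$, while $H_0$ has excitations with $Q=K=0$ and energy $O(1/L)$. So \eqref{eq:main} fails for large $L$, however small $\lambda\neq0$ is.

\appendix
\section{Wick calculus and Lieb--Robinson bounds}\label{sec:app}

Let $\mathfrak h=\ell^2(\Lambda;\mathbb C^{nN})$, on which $h$ is invertible, and let $f_\pm=1(\pm h>0)f$. The operators $b(f)=a(f_+)+a^*(f_-)$ annihilate $\Omega$. They identify $\mathcal F$ with the Fock space over $\mathfrak h$, taken with the complex structure $i\sgn h$, and $H_0=\dG(|h|)$. For contractions $\theta$ and $\xi\ge0$ that commute with $\sgn h$, second quantization satisfies
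\begin{equation}\label{eq:Gamma}
b(f)\Gamma(\theta)=\Gamma(\theta)b(\theta^*f),\qquad\big(1-\Gamma(1-\xi)\big)^2\le1-\Gamma(1-\xi)\le\dG(\xi).
\end{equation}

Put $\gamma(f)=a(f)+a^*(f)=b(f)+b^*(f)$. Let $e_i$ be the real orthonormal basis of $\mathfrak h$ formed by the standard basis vectors and their multiples by $\sqrt{-1}$. The vector $e_i$ lives at the site $p_i=(x_i,y_i)$, and $\gamma_i=\gamma(e_i)$ are the \emph{Majorana operators}. For even or odd $A$, let $\partial_iA=\frac12(\gamma_iA\mp A\gamma_i)$, so that $\norm{\partial_iA}\le\norm A$. Colons denote Wick ordering with respect to $\Omega$. The map $\partial_i$ deletes $\gamma_i$ from Wick monomials. Hence a polynomial $A$ in $d$ of the $\gamma_i$ has the expansion
\begin{equation}\label{eq:wick}
A=\sum_{i_1<\dots<i_m}c_{i_1\dots i_m}\wick{\gamma_{i_1}\cdots\gamma_{i_m}},\qquad|c_{i_1\dots i_m}|=|\omega(\partial_{i_m}\cdots\partial_{i_1}A)|\le\norm A ,
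\end{equation}
over those $d$ indices.

Let $\theta$ be a function of $h$ with $0\le\theta\le1$. The isometry $f\mapsto\theta f\oplus(1-\theta^2)^{1/2}f$ has a second quantization $\mathcal V_\theta:\mathcal F\to\mathcal F\otimes\mathcal F$. Define the contraction $\Pi_\theta A=\mathcal V_\theta^*(A\otimes1)\mathcal V_\theta$. Then
\begin{equation}\label{eq:Pi}
\Pi_\theta\wick{\gamma(f_1)\cdots\gamma(f_m)}=\wick{\gamma(\theta f_1)\cdots\gamma(\theta f_m)},\qquad(\Pi_\theta A)\Psi=\Gamma(\theta)A\Psi\quad\text{if }\Gamma(\theta)\Psi=\Psi .
\end{equation}
Differentiating the first identity along $\theta_s=\theta+s(1-\theta)$ gives, for even local $A$,
\begin{equation}\label{eq:interp}
A-\Pi_\theta A=\sum_i\int_0^1\Big(b^*((1-\theta)e_i)\,\Pi_{\theta_s}(\partial_iA)-\Pi_{\theta_s}(\partial_iA)\,b((1-\theta)e_i)\Big)ds .
\end{equation}

All observables belong to the $C^*$-algebra generated by the $\gamma_i$. We use the maximum distance on $\Lambda$, write $\aver s=1+|s|$, and set
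\[
\norm A_{m,p}=\norm A+\sum_i\aver{p_i-p}^m\norm{\partial_iA}.
\]
The maps $A\mapsto A-\gamma_i\partial_iA$ are commuting contractions. Their product over $p_i\notin S$ is the tracial conditional expectation $\E_S$ onto the algebra of $S\subset\Lambda$, which commutes with $U(N)$. Writing $B_r$ for the ball of radius $r$ around $p$, with $\E_{B_{-1}}=0$, we get
\begin{equation}\label{eq:shell}
\norm{A-\E_SA}\le\sum_{p_i\notin S}\norm{\partial_iA},\qquad\norm{(\E_{B_r}-\E_{B_{r-1}})A}\le C_m\aver r^{-m}\norm A_{m,p}.
\end{equation}
The operators $(\E_{B_r}-\E_{B_{r-1}})A$ are the \emph{shells} of $A$. With $\theta_{ij}=\operatorname{Re}\aver{e_i,\theta e_j}$,
\begin{equation}\label{eq:cov}
\partial_i\Pi_\theta A=\sum_j\theta_{ij}\,\Pi_\theta\partial_jA .
\end{equation}
The same identity holds for the automorphism $\gamma(f)\mapsto\gamma(\theta f)$ when $\theta$ is unitary. Since $h$ has finite range, and by Fourier transformation, for smooth $\zeta$ with bounded derivatives and $0<\kappa\le1$,
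\begin{equation}\label{eq:kernel}
|(e^{ith})_{ij}|\le\min\big(1,Ce^{C|t|-|p_i-p_j|}\big),\qquad|\zeta(h/\kappa)_{ij}|\le C_m\kappa^{-m-1}\aver{p_i-p_j}^{-m}.
\end{equation}

Finally we recall the Lieb--Robinson bounds \cite{LR,NSY} in the form used above. Let $H(s)=\sum_pd_p(s)$, where the $d_p(s)$ are even and self-adjoint, with $\norm{d_p(s)}_{m,p}\le M_m$ for all $m$. Let $\partial_sA(s)=i[H(s),A(s)]$. Then $\partial_iA(s)$ solves the same equation, with the graded commutator of $\partial_iH$ and $A$ as a source. The graded commutator of $A$ with an operator $B$ supported in $S$ has norm at most $2\norm B\sum_{p_j\in S}\norm{\partial_jA}$. Decomposing the $d_p$ into shells therefore gives
\[
\norm{\partial_iA(s)}\le\norm{\partial_iA(0)}+\int_0^s\sum_jC_{ij}\norm{\partial_jA(s')}\,ds',\qquad C_{ij}=O(\aver{p_i-p_j}^{-\infty}).
\]
By Gronwall's inequality with polynomial weights, forward or backward in time,
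\begin{equation}\label{eq:LR}
\norm{A(s)}_{m,p}\le C_m\norm{A(s')}_{m,p}\qquad\text{for }|s-s'|\le1 .
\end{equation}
For $H_\lambda$ with $|\lambda|\le1$, the matrix $C_{ij}$ has finite range and exponential weights may be used. Combined with $\norm{\partial_iA(t)}\le\norm A$, this gives, for $A$ supported within a fixed distance of $p$,
\begin{equation}\label{eq:LRfinite}
\norm{e^{itH_\lambda}Ae^{-itH_\lambda}}_{m,p}\le C_m\aver t^{m+2}\norm A .
\end{equation}

\end{document}
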